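\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newcommand{\be}{\mathbf{E}}
\newcommand{\bp}{\mathbf{P}}
\newcommand{\bq}{\mathbf{Q}}
\newcommand{\di}{\diamond}
\newcommand{\1}{{\bf 1}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cg}{\mathcal G}
\newcommand{\ch}{\mathcal H}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\gga}{\Gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\oom}{\Omega}
\newcommand{\si}{\sigma}
\newcommand{\vp}{\varphi}
\newcommand{\ze}{\zeta}
\newcommand{\lp}{\left(}
\newcommand{\rp}{\right)}
\newcommand{\lc}{\left[}
\newcommand{\rc}{\right]}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
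\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Reconstruction from imaginary chaos]{On the reconstruction of a one-dimensional Gaussian field from its imaginary chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We ask whether a log-correlated Gaussian field $\gga$ on an interval can be recovered, up to a constant, from its Wick exponential $e^{\di\imath\beta\gga}$, where $0<\beta<1$. In dimension two or more, Aru and Junnila proved that this is possible in the whole subcritical range. We show that dimension one has a phase transition instead: there is a universal $\beta_c\in(0,1/\sqrt2]$ such that recovery is possible below $\beta_c$ and, for nondegenerate fields, impossible above it. The proofs rely on a Wick-Taylor expansion of infinite order and on the insertion of jumps at thick points of the conjugate field.
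\end{abstract}

\subjclass[2020]{Primary 60G15; Secondary 60G20, 60G57, 60H07}
\keywords{Log-correlated fields, imaginary multiplicative chaos, Wick products, reconstruction}

\maketitle

\section{Introduction}
\label{sec:intro}

Since Kahane's work \cite{Ka}, exponentials of Gaussian fields with a logarithmic covariance have become basic objects of probability theory (see \cite{RV} for a survey). The case of a purely imaginary exponent, studied in \cite{JSW,LRV}, arises in the sine-Gordon model, in the XOR-Ising model and in random matrix theory. Such a field is only a distribution, so that its exponential is defined as a renormalized limit, and one may wonder whether information is lost in this limit.

\smallskip

For a real exponent nothing is lost: the field can be read from the logarithm of the mass of small balls \cite{BSS,Vi}. For an imaginary exponent the logarithm is multivalued, and one has to unwind a phase. Aru and Junnila \cite{AJ} proved that in dimension $d\ge2$ the imaginary chaos still determines the gradient of the field, for every value of the parameter $\beta$ in the subcritical range $(0,\sqrt d)$. Their theorem leaves out the case $d=1$, which to our knowledge has remained open for every $\beta$. This case is the subject of the present article.

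\smallskip

We shall work with the following class of fields.

\begin{hypothesis}\label{hyp:field}
Let $I$ be a bounded open interval, and let $\gga$ be a centered Gaussian distribution on $I$ with covariance kernel
$$
\be[\gga(s)\gga(t)]=\log\frac1{|s-t|}+g(s,t).
$$
We consider two conditions on this kernel.

\smallskip

\noindent
\textit{(1) Regularity:} The function $g$ is continuous and belongs to $H^1_{\rm loc}(I\times I)$.

\smallskip

\noindent
\textit{(2) Nondegeneracy:} We have $g\in H^1(I\times I)$, and there is $c>0$ such that $\be[\gga(f)^2]\ge c\|f\|^2_{H^{-1/2}(\R)}$ for all real $f\in C_c^\infty(I)$.
\end{hypothesis}

Condition (1) is always in force. Condition (2) is only used for the negative results, and it holds automatically on small enough subintervals (Lemma \ref{lem:equiv}). Fix a smooth even probability density $\rho$ supported in $[-1,1]$, and set $\gga_\ep=\gga*\rho_\ep$ with $\rho_\ep=\ep^{-1}\rho(\cdot/\ep)$. For $\beta\in(0,1)$, the imaginary chaos of $\gga$ is the random distribution
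\begin{equation}\label{eq:def-mu}
\mu=\lim_{\ep\to0}\exp\lp\imath\beta\gga_\ep+\frac{\beta^2}{2}\be[\gga_\ep^2]\rp .
\end{equation}
The question is whether the derivative $\gga'$ is measurable with respect to $\mu$. Here and below, measurability is understood up to null sets.

\smallskip

The proof in \cite{AJ} uses the first order chain rule, which formally says that $\bar\mu\,\nabla\mu$ is a multiple of $\nabla\gga$. First order rules are known to be insufficient for very irregular functions of one variable. For Gaussian processes with an arbitrarily small H\"older exponent $\ga$, Hu, Jolis and Tindel \cite{HJT} got around this difficulty by means of Wick-Taylor sums
\begin{equation}\label{eq:hjt}
\sum_{r\le N}\frac1{r!}\,G^{(r)}(x_s)\di(x_t-x_s)^{\di r},\qquad N=\lfloor1/\ga\rfloor ,
\end{equation}
together with an exact computation of the corrections between Wick products and ordinary products. Section \ref{sec:wick} uses an analogue of these sums and corrections at the endpoint $\ga=0$, since $\gga$ can be seen as a fractional Brownian motion with vanishing Hurst parameter \cite{NR}. We must then take $N=\infty$, and no term gains a power of the scale. However, the term of order $r$ gains a factor $\beta^r$, and the corrections add up to a \emph{positive} deterministic weight, which has no effect on phases. We obtain three results.

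\smallskip

\noindent
\textbf{(1)} If $\beta$ is smaller than a universal constant, then $\gga'$ is measurable with respect to $\mu$ (Theorem \ref{thm:small}). The expansion shows that, when one zooms in on any point, the phase of a local average of $\mu$ is close to the local average of $\beta\gga$ at more than half of the scales. A mean value argument then prevents two fields with the same chaos from drifting apart by half a turn.

\smallskip

\noindent
\textbf{(2)} If $1/\sqrt2<\beta<1$ and $\gga$ is nondegenerate, then no linear observable of $\gga$ can be recovered, even with positive probability. Namely, for every nonzero real $f\in C_c^\infty(I)$ and every Borel function $F$,
\begin{equation}\label{eq:no-intro}
\bp\big(\gga(f)=F(\mu)\big)=0
\end{equation}
(Theorem \ref{thm:large}). The theorem of \cite{AJ} is thus false in dimension one. The reason is that a jump of size $\pm\pi/\beta$ can be inserted at a random point without changing the null sets of the law of $\gga$, whereas the chaos does not see the sign of this jump.

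\smallskip

\noindent
\textbf{(3)} The possibility of reconstruction is monotone in $\beta$. Consequently there is a number
$$
0<\beta_c\le 1/\sqrt2,
$$
depending neither on $I$ nor on $g$, such that $\gga'$ is measurable with respect to $\mu$ when $\beta<\beta_c$, and is not when $\beta>\beta_c$ and $\gga$ is nondegenerate. This is our main result, Theorem~\ref{thm:main}. We do not compute $\beta_c$, nor do we decide what happens at $\beta=\beta_c$.

\smallskip

Two other sources should be acknowledged. Garban and Sep\'ulveda \cite{GS} found a reconstruction transition for the two-dimensional \emph{lattice} free field observed modulo a period. As they do, we compare two conditionally independent copies of the field through a Peierls type bound. Besides, item (2) uses the description of real multiplicative chaos by randomized shifts, for which we refer to Shamov \cite{Sh}.

\smallskip

The article is divided as follows. Section \ref{sec:prelim} collects some Gaussian tools and reduces the problem to a single reference field. The Wick-Taylor expansion is derived and estimated in Section \ref{sec:wick}, and applied to small values of $\beta$ in Section \ref{sec:small}. Section \ref{sec:large} deals with large values of $\beta$ and with the transition. Two technical lemmas are proved in the Appendix.

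\section{Some elements of Gaussian analysis}
\label{sec:prelim}

Test functions for the field are real valued, and $\|\cdot\|_p$ is the norm of $L^p(\oom)$. We write $C$ for a universal constant which may change from line to line. Other dependences are shown by subscripts.

\subsection{Wick products and imaginary chaos}

We refer to \cite{Ja} for the Wick product $\di$. If $Y$ is a centered Gaussian variable and $\la\in\C$, then
$$
e^{\di\la Y}=\sum_{r\ge0}\frac{\la^r}{r!}\,Y^{\di r}=\exp\lp\la Y-\frac{\la^2}2\be[Y^2]\rp .
$$
For $Y_1,Y_2$ in a Gaussian space, and a $\si$-field $\cg$ generated by elements of this space, we have
\begin{equation}\label{eq:wick-rules}
\be[Y_1^{\di r}\,Y_2^{\di r'}]=\1_{(r=r')}\,r!\,\be[Y_1Y_2]^r,
\qquad
\be[e^{\di\la Y_1}\,|\,\cg]=e^{\di\la\be[Y_1|\cg]} .
\end{equation}
We also need hypercontractivity: if $T$ lies in the Wiener chaos of order $r$ and $p\ge2$, then
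\begin{equation}\label{eq:hyper}
\|T\|_p\le(p-1)^{r/2}\|T\|_2 .
\end{equation}

The next identity is the version of (\ref{eq:hjt}) with $N=\infty$ for an imaginary exponential. Its proof is the generating function computation behind the correction formula of \cite{HJT}.

\begin{lemma}\label{lem:taylor}
Let $(A,Y)$ be a centered Gaussian vector and $G(a)=\exp(\imath\beta a+\frac{\beta^2}2\be[A^2])$. Then
\begin{equation}\label{eq:taylor}
e^{\di\imath\beta(A+Y)}=\sum_{r\ge0}\frac1{r!}\,G^{(r)}(A)\di Y^{\di r}
=G(A)\,e^{\beta^2\be[AY]}\sum_{r\ge0}\frac{(\imath\beta)^r}{r!}\,Y^{\di r}.
\end{equation}
\end{lemma}

\begin{proof}
Since $G(A)=e^{\di\imath\beta A}$, we have for all $\la\in\C$
$$
G(A)\di e^{\di\la Y}=e^{\di(\imath\beta A+\la Y)}=G(A)\,e^{-\imath\beta\la\be[AY]}\,e^{\di\la Y}.
$$
Take $\la=\imath\beta$ and use $G^{(r)}=(\imath\beta)^rG$.
\end{proof}

Let us also recall from \cite{JSW} the meaning of (\ref{eq:def-mu}). Let $\beta\in(0,1)$, let $J\subset I$ be compact, and let $f$ be continuous and supported in $J$. Then $\int f\,e^{\di\imath\beta\gga_\ep}$ converges in $L^2(\oom)$ to a limit $\mu(f)$, and for small $\ep$
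\begin{equation}\label{eq:L2-mu}
\Big\|\int f(t)\,e^{\di\imath\beta\gga_\ep(t)}\,dt\Big\|_2\le C_{\beta,g,J}\,\sup|f| .
\end{equation}
The convergence also holds in probability in $H^{-1}_{\rm loc}(I)$. All our fields and chaoses are considered as random elements of this Polish space.

\subsection{A reference field}
\label{sec:reference}

On $\T=\R/2\pi\Z$, consider the random Fourier series
\begin{equation}\label{eq:def-X}
X(t)=\xi_0+\sum_{m\ge1}\frac{\xi_m\cos mt+\eta_m\sin mt}{\sqrt m},
\end{equation}
where the $\xi_m,\eta_m$ are independent standard Gaussian variables. Its partial sum over $m\le N$, including $\xi_0$, is denoted by $S_NX$. The covariance of $X$ is $K(s-t)$, where
\begin{equation}\label{eq:K}
K(u)=1-\log|2\sin(u/2)|=\log\frac1{|u|}+1+O(u^2),\qquad |u|\le1 .
\end{equation}
We set $I_0=(0,1)$ and call $\bq$ the law of the restriction of $X$ to $I_0$.

\smallskip

An affine change of variable adds a constant to $g$, preserves both conditions of Hypothesis~\ref{hyp:field} and transports the chaos. We can therefore assume that $I=I_0$ whenever this is convenient. The following lemma is proved in the Appendix.

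\begin{lemma}\label{lem:equiv}
Let $\gga$ satisfy condition (1) of Hypothesis \ref{hyp:field} on $I_0$.

\noindent
\emph{(i)} If $\gga$ is nondegenerate, then its law is equivalent to $\bq$.

\noindent
\emph{(ii)} In any case, each point of $I_0$ lies in an open interval on which $\gga$ is nondegenerate.
\end{lemma}

The number $c_\ep=\exp(\frac{\beta^2}2\be[X_\ep(t)^2])$ does not depend on $t$, and $c_\ep\le C_\rho\,\ep^{-\beta^2/2}$. There is a Borel map $M_\beta$ such that
\begin{equation}\label{eq:def-M}
c_\ep\,e^{\imath\beta\,\om*\rho_\ep}\longrightarrow M_\beta(\om)\quad\mbox{in }H^{-1}_{\rm loc}(I_0),
\end{equation}
in probability under $\bq$, and hence under any law which is absolutely continuous with respect to $\bq$. In particular, $M_\beta(X)$ is the chaos of $X$ on $I_0$.

\begin{remark}\label{rmk:same}
Let $\gga$ be nondegenerate on $I_0$, with chaos $\mu$. The difference $\be[X_\ep(t)^2]-\be[\gga_\ep(t)^2]$ converges locally uniformly to $1-g(t,t)$. By (\ref{eq:L2-mu}) and (\ref{eq:def-M}) we get
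$$
M_\beta(\gga)(f)=\mu(fv),\qquad v(t)=e^{\beta^2(1-g(t,t))/2}.
$$
Since $v$ is positive and continuous, (\ref{eq:L2-mu}) and a uniform approximation of $f/v$ by smooth functions show that $\mu$ and $M_\beta(\gga)$ generate the same $\si$-field.
\end{remark}

Our problem is thus reduced to the following property of $\bq$.

\begin{definition}\label{def:R}
We say that $(R_\beta)$ holds if, for every $f\in C_c^\infty(I_0)$ with $\int f=0$, there is a Borel function $F$ such that $\om(f)=F(M_\beta(\om))$ for $\bq$-almost every $\om$.
\end{definition}

We shall check it by a standard coupling criterion.

\begin{lemma}\label{lem:coupling}
Property $(R_\beta)$ is equivalent to the following one: whenever $\om^1,\om^2$ are defined on the same probability space, both have law $\bq$ and satisfy $M_\beta(\om^1)=M_\beta(\om^2)$ almost surely, the distribution $\om^1-\om^2$ is almost surely a constant function.
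\end{lemma}

\begin{proof}
Under $(R_\beta)$ we have $\om^1(f')=\om^2(f')$ almost surely, for all $f$ in a countable dense family of test functions. Hence $\om^1-\om^2$ is constant. Conversely, sample $\om^1$ and $\om^2$ independently from the conditional law of $\om$ given $M_\beta(\om)$. They have law $\bq$ and the same chaos, so that $\om^1(f)=\om^2(f)$ whenever $\int f=0$. The conditional variance of $\om(f)$ given $M_\beta(\om)$ is therefore zero.
\end{proof}

\section{Wick-Taylor expansion of the chaos}
\label{sec:wick}

In this section $\mu=M_\beta(X)$. Our aim is to expand $\mu$ around a local average of $X$, which plays the role of $x_s$ in (\ref{eq:hjt}).

\subsection{Expansion around a local average}

The averages will be taken against a particular kernel. Let $\psi$ be the density of $\sum_{k\ge1}2^{-k}U_k$, where the $U_k$ are independent and uniform on $[0,1]$ (see \cite{Fa}). It is supported in $[0,1]$, and it is smooth because its Fourier transform decays faster than any power. Set
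$$
\psi_{x,y}(t)=\frac1y\,\psi\lp\frac{t-x}y\rp,\qquad
\dot\psi_{x,y}(t)=\frac1y\,\psi'\lp\frac{t-x}y\rp .
$$
Conditioning on $U_1$ gives the relation which motivates this choice:
\begin{equation}\label{eq:refine}
\psi_{x,y}=\frac2y\int_x^{x+y/2}\psi_{x',y/2}\,dx' .
\end{equation}

Fix now $y=2^{-n}$ and $x$ such that the window $W=[x,x+2y]$ is contained in $I_0$. For a smooth function $f$ supported in $W$, define
\begin{equation}\label{eq:def-Z}
A=X(\psi_{x,y}),\qquad Z(f)=y^{\beta^2/2}\,e^{-\imath\beta A}\,\mu(f).
\end{equation}
For $k\ge0$, let $X^k$ be the part of the series (\ref{eq:def-X}) with $2^k\le m<2^{k+1}$. These blocks are independent. For $j\ge0$ we set
$$
\cg_j=\si\big(X^k;\,|k-n|<j\big),\qquad
Y_j(t)=\sum_{|k-n|<j}\big(X^k(t)-X^k(\psi_{x,y})\big).
$$
Thus $\cg_0$ is trivial and $Y_0=0$.

\begin{proposition}\label{prop:expansion}
There is a deterministic positive function $w$ on $W$ such that
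\begin{equation}\label{eq:Zj}
Z_j(f):=\be[Z(f)\,|\,\cg_j]=\sum_{r\ge0}\frac{(\imath\beta)^r}{r!}\int f(t)\,w(t)\,Y_j(t)^{\di r}\,dt ,
\end{equation}
and $Z_j(f)$ converges to $Z(f)$ in $L^2(\oom)$ as $j\to\infty$. Moreover,
\begin{equation}\label{eq:w}
w(x+uy)=\exp\big(\beta^2\,[q(u)+O(y^2)]\big),\qquad u\in[0,2],
\end{equation}
where the continuous function $q$ and the implied constant are universal.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:taylor} with $Y=X_\ep(t)-A$ and integrate against $f$. This yields
\begin{equation}\label{eq:Z-lim}
Z(f)=L^2(\oom)\mbox{-}\lim_{\ep\to0}\int f(t)\,w_\ep(t)\,e^{\di\imath\beta(X_\ep(t)-A)}\,dt ,
\end{equation}
where
$$
w_\ep(t)=y^{\beta^2/2}\exp\lp\beta^2\be[AX_\ep(t)]-\frac{\beta^2}2\be[A^2]\rp .
$$
Since $\be[AX_\ep(\cdot)]=K*\psi_{x,y}*\rho_\ep$, the functions $w_\ep$ converge uniformly to a limit $w$. When we insert (\ref{eq:K}), the terms in $\log y$ cancel, and we obtain (\ref{eq:w}) with
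$$
q(u)=\frac12+\int\psi(v)\log\frac1{|u-v|}\,dv-\frac12\iint\psi(v)\psi(v')\log\frac1{|v-v'|}\,dv\,dv' .
$$
Next, $\be[X_\ep(t)-A\,|\,\cg_j]=Y_j*\rho_\ep(t)$, and $Y_j$ is a trigonometric polynomial. Conditioning (\ref{eq:Z-lim}) by means of (\ref{eq:wick-rules}) and letting $\ep\to0$, we get $Z_j(f)=\int fw\,e^{\di\imath\beta Y_j}$, which is (\ref{eq:Zj}). Finally, $X_\ep(t)-A$ does not involve $\xi_0$. Hence $Z(f)$ is measurable with respect to $\bigvee_j\cg_j$, and the martingale $Z_j(f)$ converges to it.
\end{proof}

\subsection{Term by term estimates}

We now show that $Z(f)$ depends mostly on the blocks $X^k$ with $k$ close to $n$. For $s,t\in W$, denote by $\ka_k(s,t)$ the covariance of $X^k(s)-X^k(\psi_{x,y})$ and $X^k(t)-X^k(\psi_{x,y})$. The proof of the next lemma is postponed to the Appendix.

\begin{lemma}\label{lem:blocks}
There is a universal $C_1$ such that, for distinct $s,t\in W$ and $\tau=|s-t|/y$,
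$$
|\ka_k(s,t)|\le C_1\,2^{-|k-n|/4}\,\tau^{-1/4},
\quad\mbox{and}\quad
\sum_{k\ge0}|\ka_k(s,t)|\le C_1\lp1+\log\frac2\tau\rp .
$$
\end{lemma}

\begin{proposition}\label{prop:moments}
Let $\la=(4C_1)^{-1/2}$, and let $p\ge2$ satisfy $\beta\sqrt p\le\la/2$. If $f$ is real, smooth, supported in $W$ and bounded by $1/y$, then for all $j\ge1$
\begin{equation}\label{eq:moments}
\|Z_j(f)-Z_{j-1}(f)\|_p+\beta\,\Big\|\int f\,(Y_j-Y_{j-1})\Big\|_p\le C\,\beta\sqrt p\;2^{-j/8}.
\end{equation}
Furthermore, $|Z_0(f)-\int f|\le C\beta^2$.
\end{proposition}

\begin{proof}
By (\ref{eq:w}) we have $|w-1|\le C\beta^2$. The last claim follows, since $Z_0(f)=\int fw$.

According to (\ref{eq:Zj}), we have $Z_j(f)-Z_{j-1}(f)=\sum_{r\ge1}(\imath\beta)^rT_r$, where
$$
T_r=\frac1{r!}\int f(t)\,w(t)\,\big(Y_j(t)^{\di r}-Y_{j-1}(t)^{\di r}\big)\,dt
$$
belongs to the Wiener chaos of order $r$. Let $R_j=\sum_{|k-n|<j}\ka_k$ be the covariance of $Y_j$. Since $\be[Y_j(s)Y_{j-1}(t)]=R_{j-1}(s,t)$, relation (\ref{eq:wick-rules}) gives
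$$
\sum_{r\ge1}\la^{2r}\|T_r\|_2^2=\iint(fw)(s)\,(fw)(t)\lp e^{\la^2R_j(s,t)}-e^{\la^2R_{j-1}(s,t)}\rp ds\,dt .
$$
By Lemma \ref{lem:blocks} and our choice of $\la$, the modulus of the last factor is at most
$$
\la^2\,|R_j-R_{j-1}|\,\exp\Big(\la^2\sum_k|\ka_k|\Big)\le C\,2^{-j/4}\,\tau^{-1/2}.
$$
This singularity is integrable, so that $\|T_r\|_2\le C\la^{-r}2^{-j/8}$. Invoking (\ref{eq:hyper}), we end up with
$$
\|Z_j(f)-Z_{j-1}(f)\|_p\le C\,2^{-j/8}\sum_{r\ge1}\lp\frac{\beta\sqrt p}{\la}\rp^r\le C\,\beta\sqrt p\;2^{-j/8}.
$$
The second term in (\ref{eq:moments}) is $\beta\|T_1\|_p$ with $w$ replaced by $1$, and obeys the same bound.
\end{proof}

\subsection{A law of large numbers}

We now let $x$ vary, and compare the local averages of $\mu$ and $X$ through the function
\begin{equation}\label{eq:def-zeta}
\ze_n(x)=y^{\beta^2/2}\,e^{-\imath\beta X(\psi_{x,y})}\,\mu(\psi_{x,y}),\qquad y=2^{-n}.
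\end{equation}

\begin{proposition}\label{prop:lln}
Let $J\subset I_0$ be a compact interval and $a_\beta=\int\psi\,e^{\beta^2q}>0$. Then $\be\|\ze_n\|^2_{L^2(J)}$ remains bounded as $n\to\infty$. For any random element $h$ of $L^2(J;\C)$, defined on the same probability space and possibly depending on $X$, we have
$$
\int_Jh\,\ze_n\longrightarrow a_\beta\int_Jh\quad\mbox{in probability}.
$$
\end{proposition}

\begin{proof}
We have $\be|\ze_n(x)|^2=y^{\beta^2}\iint\psi_{x,y}(s)\psi_{x,y}(t)\,e^{\beta^2K(s-t)}\,ds\,dt\le C_\beta$, because $\beta<1$. By Proposition \ref{prop:expansion}, $\be[\ze_n(x)]=\int\psi_{x,y}\,w$ converges to $a_\beta$ uniformly on $J$.

Take $x\ne x'$, and $n$ so large that their windows are disjoint. Call $w$ and $\tilde w$ the corresponding weights. From (\ref{eq:Z-lim}) and (\ref{eq:wick-rules}) we get
$$
\be\big[\ze_n(x)\overline{\ze_n(x')}\big]=\iint(\psi_{x,y}w)(s)\,(\psi_{x',y}\tilde w)(t)\,e^{\beta^2D(s,t)}\,ds\,dt ,
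$$
where $D(s,t)$ is the average of
$$
K(s-t)-K(s-t')-K(s'-t)+K(s'-t')
$$
against $\psi_{x,y}(s')\psi_{x',y}(t')\,ds'dt'$. Since $K$ is continuous at $x-x'$, $D$ tends to $0$ uniformly on the domain of integration. The covariance of $\ze_n(x)$ and $\ze_n(x')$ thus tends to $0$, and dominated convergence proves the claim for a deterministic $h$.

For a random $h$, let $h_m$ be its projection on the first $m$ vectors of an orthonormal basis of $L^2(J;\C)$. The claim holds for $h_m$ by linearity. The remainder is at most $\|h-h_m\|_{L^2(J)}\|\ze_n-a_\beta\|_{L^2(J)}$, which tends to $0$ in probability as $m\to\infty$, uniformly in large $n$.
\end{proof}

\section{Reconstruction for small values of $\beta$}
\label{sec:small}

Consider two fields $\om^1,\om^2$ with the same chaos, and set $\vp=\beta(\om^1-\om^2)$. We shall prove that $\vp$ is constant along the following lines.

\smallskip

\noindent
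\textbf{(i)} Along every nested sequence of windows, $\ze_n$ has a positive real part at more than half of the scales.

\smallskip

\noindent
\textbf{(ii)} If one local average of $\vp$ were an odd multiple of $\pi$, then (\ref{eq:refine}) would produce such an average at every smaller scale. This contradicts (i), and so $\vp$ is a bounded function.

\smallskip

\noindent
\textbf{(iii)} This function is identified thanks to Proposition \ref{prop:lln}.

\subsection{Good and bad cells}

A \emph{cell} of generation $n$ is a dyadic interval $Q=[x,x+y)$, with $y=2^{-n}$ and $x\in y\Z$, whose window $[x,x+2y]$ is contained in $I_0$. With $Z$ given by (\ref{eq:def-Z}), we attach to $Q$ the random vector
$$
V_Q=\Big(Z(\psi_{x,y})-1,\ \ u\mapsto Z(\dot\psi_{x+uy,y}),\ \ u\mapsto\beta X(\dot\psi_{x+uy,y})\Big)
$$
in the Hilbert space $\C\oplus L^2(0,1)\oplus L^2(0,1)$, whose norm is written $|\cdot|$. The cell is \emph{good} if $|V_Q|\le1/4$, and \emph{bad} otherwise. This only depends on the restriction of $X$ to $I_0$, so that the notion makes sense for any field with law $\bq$.

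\begin{lemma}\label{lem:good}
If $Q$ is a good cell of generation $n$, then ${\rm Re}\,\ze_n(x')>0$ for all $x'\in Q$.
\end{lemma}

\begin{proof}
We have $\partial_u\psi_{x+uy,y}=-\dot\psi_{x+uy,y}$. Integrating in $u$, we get $|Z(\psi_{x',y})-1|\le1/2$ and $\beta|X(\psi_{x',y})-A|\le1/4$. Hence
$$
\ze_n(x')=e^{-\imath\beta(X(\psi_{x',y})-A)}\,Z(\psi_{x',y})
$$
is nonzero, with an argument of modulus at most $1/4+\pi/6<\pi/2$.
\end{proof}

The \emph{successors} of $Q=[x,x+y)$ are the three dyadic intervals of length $y/2$ contained in $[x,x+3y/2)$. Their windows lie inside the window of $Q$, so they are cells too. A \emph{chain} is a sequence of cells in which each term is a successor of the previous one.

\begin{proposition}\label{prop:chains}
There is a universal $\beta_0>0$ such that the following holds almost surely when $0<\beta\le\beta_0$. For every cell $Q$ and all $N$ large enough, every chain of $N$ cells starting from $Q$ contains fewer than $N/2$ bad cells.
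\end{proposition}

\begin{proof}
We proceed in two steps.

\smallskip

\noindent
{\it Step 1: Localization in frequency.} Let $Q$ be a cell of generation $n$, and set $\Delta_j=\be[V_Q|\cg_j]-\be[V_Q|\cg_{j-1}]$. The functions $f=\dot\psi_{x+uy,y}$ have zero integral, so that $X(f)$ does not involve $\xi_0$ and $\be[X(f)|\cg_j]=\int fY_j$. By martingale convergence, $V_Q=\be[V_Q]+\sum_{j\ge1}\Delta_j$.

Take $p=784$. If $\beta\sqrt p\le\la/2$, Proposition \ref{prop:moments} and Minkowski's inequality provide a universal $C_2$ such that
$$
|\be[V_Q]|\le C_2\beta^2,\qquad \big\||\Delta_j|\big\|_p\le C_2\,\beta\,2^{-j/8}.
$$
Define $c_1$ by $c_1\sum_{j\ge1}2^{-j/16}=1/8$. Choose $\beta_0\in(0,1)$ such that $\beta_0\sqrt p\le\la/2$, $C_2\beta_0^2\le1/8$ and $C_2\beta_0\le c_1$, and let $\beta\le\beta_0$. Outside a null set, if $Q$ is bad then one of the events
$$
B_{Q,j}=\big\{|\Delta_j|>c_12^{-j/16}\big\},\qquad j\ge1,
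$$
occurs. The event $B_{Q,j}$ only depends on the blocks $X^k$ with $|k-n|<j$, and Markov's inequality gives
\begin{equation}\label{eq:BQj}
\bp(B_{Q,j})\le2^{-jp/16}=2^{-49j}.
\end{equation}

\smallskip

\noindent
{\it Step 2: Counting.} Fix a chain $(Q_n)_{n_0\le n<n_0+N}$, indexed by generations. Suppose that the set $S$ of indices of its bad cells has at least $N/2$ elements. For $n\in S$, choose $j_n$ such that $B_{Q_n,j_n}$ occurs. The sets $\{k\in\Z;\,|k-n|<j_n\}$, $n\in S$, cover $S$. By the Vitali covering lemma, there is $S'\subset S$ for which they are pairwise disjoint and have total cardinality at least $|S|/3$. In particular $\sum_{n\in S'}j_n\ge N/12$.

For any deterministic choice of $S'$ and $(j_n)_{n\in S'}$ with disjoint sets, the events $B_{Q_n,j_n}$ are independent. Let us encode such a choice by setting $j_n=0$ for $n\notin S'$. Owing to (\ref{eq:BQj}), the probability that our chain has at least $N/2$ bad cells is bounded by
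$$
\sum_{(j_n):\,\sum j_n\ge N/12}2^{-49\sum j_n}\le2^{-4N}\Big(\sum_{j\ge0}2^{-j}\Big)^N=8^{-N}.
$$
There are $3^{N-1}$ chains of $N$ cells starting from a given cell, and countably many cells. The Borel-Cantelli lemma ends the proof.
\end{proof}

\subsection{Unwinding the phase}

We can now carry out points (ii) and (iii) of our program.

\begin{theorem}\label{thm:small}
Let $0<\beta\le\beta_0$. If $\om^1,\om^2$ both have law $\bq$ and $M_\beta(\om^1)=M_\beta(\om^2)$ almost surely, then $\om^1-\om^2$ is almost surely a constant belonging to $\frac{2\pi}\beta\Z$. In particular $(R_\beta)$ holds.
\end{theorem}

\begin{proof}
Set $\vp=\beta(\om^1-\om^2)$. For $n\ge2$ and $x\in J_n:=(2^{-n},1-2^{1-n})$, let $\vp_n(x)=\vp(\psi_{x,2^{-n}})$. This is a continuous function of $x$, and the dyadic interval of generation $n$ containing $x$ is a cell. Let $\ze^1_n,\ze^2_n$ be the functions (\ref{eq:def-zeta}) built from $\om^1,\om^2$. Since the two chaoses coincide, we have
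\begin{equation}\label{eq:link}
\ze_n^2(x)=e^{\imath\vp_n(x)}\,\ze_n^1(x).
\end{equation}
We work on the almost sure event where the conclusion of Proposition \ref{prop:chains} holds for both fields.

\smallskip

\noindent
{\it Step 1: Odd multiples of $\pi$ are avoided.} By (\ref{eq:refine}) and the mean value theorem, for every $x\in J_n$ there is a point $x'$ such that
\begin{equation}\label{eq:mean-value}
x'\in[x,x+2^{-n-1}]\subset J_{n+1},\qquad \vp_{n+1}(x')=\vp_n(x).
\end{equation}
Assume that $\vp_{n_0}(x_{n_0})\in\pi+2\pi\Z$ for some $n_0$ and $x_{n_0}\in J_{n_0}$. Iterating (\ref{eq:mean-value}), we find points $x_n$, $n\ge n_0$, with $\vp_n(x_n)=\vp_{n_0}(x_{n_0})$, and such that the cells $Q_n\ni x_n$ of generation $n$ form a chain. Relation (\ref{eq:link}) gives $\ze_n^2(x_n)=-\ze_n^1(x_n)$. By Lemma \ref{lem:good}, each $Q_n$ is then bad for at least one of the two fields. But for large $N$, each field has fewer than $N/2$ bad cells among the first $N$ ones. This is a contradiction.

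\smallskip

\noindent
{\it Step 2: The distribution $\vp$ is a bounded function.} By Step 1 and continuity, there are integers $l_n$ such that $|\vp_n-2\pi l_n|<\pi$ on $J_n$. According to (\ref{eq:mean-value}), $l_n$ is equal to an integer $l$ which does not depend on $n$. Since $\vp_n\to\vp$ in the sense of distributions, $\vp$ is a function and
\begin{equation}\label{eq:bounded}
|\vp-2\pi l|\le\pi\quad\mbox{almost everywhere on }I_0 .
\end{equation}
The $\vp_n$ are mollifications of this function, so that they converge to it in $L^2_{\rm loc}(I_0)$.

\smallskip

\noindent
{\it Step 3: Identification.} Let $J\subset I_0$ be a compact interval. By (\ref{eq:link}), for large $n$,
$$
\int_J\ze_n^2=\int_Je^{\imath\vp}\,\ze_n^1+\int_J\big(e^{\imath\vp_n}-e^{\imath\vp}\big)\,\ze_n^1 .
$$
The last term is bounded by $\|\vp_n-\vp\|_{L^2(J)}\|\ze^1_n\|_{L^2(J)}$, and tends to $0$ in probability. Applying Proposition \ref{prop:lln} to the other two, we get $a_\beta|J|=a_\beta\int_Je^{\imath\vp}$ almost surely. Hence $e^{\imath\vp}=1$ almost everywhere on $J$, and thus on $I_0$. Together with (\ref{eq:bounded}) this yields $\vp=2\pi l$. Property $(R_\beta)$ now follows from Lemma \ref{lem:coupling}.
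\end{proof}

\section{Loss of information and phase transition}
\label{sec:large}

We turn to the opposite situation, and construct two different fields with the same chaos. The two regimes will then be connected by a monotonicity argument.

\subsection{Insertion of a jump}

The conjugate of the field $X$ is
$$
\tilde X(x)=\sum_{m\ge1}\frac{\eta_m\cos mx-\xi_m\sin mx}{\sqrt m}.
$$
It is a function of $X$, and has covariance $K-1$. The covariance between $X$ and $\tilde X$ is the sawtooth function
\begin{equation}\label{eq:saw}
s_x(t):=\sum_{m\ge1}\frac{\sin m(t-x)}m=\frac\pi2\,{\rm sign}(t-x)-\frac{t-x}2,
\end{equation}
where the second equality holds for $t,x\in I_0$. Weighting the law of $X$ by a real exponential of $\tilde X(x)$ therefore creates a jump at $x$. To make this precise we use the following classical result (see \cite{Ka,RV}, and \cite{Be} for a short proof of the convergence).

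\begin{proposition}\label{prop:gmc}
Let $J\subset I_0$ be a compact interval of positive length, and let $\ga\in\R$ with $|\ga|<\sqrt2$. There is a finite random measure $\nu_\ga(X;dx)$ on $J$ such that $\int_{J'}e^{\di\ga\tilde X_\ep(x)}dx$ converges to $\nu_\ga(X;J')$ in $L^1(\oom)$, for every interval $J'\subset J$. Almost surely, this measure is nonzero and has no atom.
\end{proposition}

The next lemma is an instance of the randomized shifts of \cite{Sh}. We include its proof for completeness.

\begin{lemma}\label{lem:shift}
Let $J$ and $\ga$ be as above, and let $U$ be uniform on $J$ and independent of $X$. Let $(k_x)_{x\in J}$ be a measurable family of smooth real functions on $\T$, and set $\hat X=X+\ga(s_U+k_U)$. Then:

\noindent
\emph{(i)} The law of $\hat X$ is equivalent to the law of $X$.

\noindent
\emph{(ii)} For every Borel function $H$, we have $\bp(U=H(\hat X))=0$.
\end{lemma}

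\begin{proof}
Assume first that $k=0$. Adding $\ga s_x$ to $X$ shifts $(\xi_m,\eta_m)$ by $\ga m^{-1/2}(-\sin mx,\cos mx)$. Let $\Phi(X)$ be a bounded function of the coefficients with $m\le N$, and let $J'\subset J$ be an interval. The finite dimensional Cameron-Martin formula, followed by (\ref{eq:wick-rules}) and Proposition \ref{prop:gmc}, gives
\begin{align*}
\int_{J'}\be[\Phi(X+\ga s_x)]\,dx&=\int_{J'}\be\big[\Phi(X)\,e^{\di\ga S_N\tilde X(x)}\big]\,dx\\
&=\lim_{\ep\to0}\int_{J'}\be\big[\Phi(X)\,e^{\di\ga\tilde X_\ep(x)}\big]\,dx=\be[\Phi(X)\,\nu_\ga(X;J')].
\end{align*}
By a monotone class argument, the law of $(U,X+\ga s_U)$ is $|J|^{-1}\nu_\ga(\om;dx)\,\bp(X\in d\om)$. Claim (i) follows because $\nu_\ga$ is almost surely nonzero, and claim (ii) because it has no atom.

In the general case, each $k_x$ belongs to the Cameron-Martin space of $X$. Conditioning on $U$, we see that $(U,X+\ga k_U)$ and $(U,X)$ have equivalent laws. The same is true for their images under $(x,\om)\mapsto(x,\om+\ga s_x)$, and both claims only depend on the null sets of this image.
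\end{proof}

\begin{theorem}\label{thm:large}
Let $1/\sqrt2<\beta<1$, and let $\gga$ satisfy both conditions of Hypothesis \ref{hyp:field}, with chaos $\mu$. Then (\ref{eq:no-intro}) holds for every nonzero real $f\in C_c^\infty(I)$ and every Borel function $F$. Moreover, $(R_\beta)$ fails.
\end{theorem}

\begin{proof}
We can assume that $I=I_0$. By Lemma \ref{lem:equiv} and Remark \ref{rmk:same}, both claims follow if we prove that, for all such $f$ and $F$,
\begin{equation}\label{eq:no-Q}
\bq\big(\om(f)=F(M_\beta(\om))\big)=0 .
\end{equation}

\noindent
{\it Step 1: Two fields with the same chaos.} Choose a compact interval $J\subset I_0$ of positive length on which $f$ does not vanish, and take $U$ as in Lemma \ref{lem:shift}. Let $\ell$ be a smooth function on $\T$ with $\ell(t)=t/2$ on $[0,1]$, and set $k_x=\ell+(\pi-x)/2$. By (\ref{eq:saw}), we have $s_x+k_x=\pi\1_{(x,1)}$ almost everywhere on $I_0$. Define
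$$
X^\pm=X\pm\frac1\beta\,(s_U+k_U).
$$
Since $1/\beta<\sqrt2$, Lemma \ref{lem:shift} applies to both fields. In particular their restrictions to $I_0$ have laws equivalent to $\bq$, and they satisfy (\ref{eq:def-M}). On the other hand,
\begin{equation}\label{eq:diff}
X^+-X^-=\frac{2\pi}\beta\,\1_{(U,1)}\quad\mbox{on }I_0 .
\end{equation}
Let $h\in C_c^\infty(I_0)$. For small $\ep$, the functions $e^{\imath\beta X^+_\ep}$ and $e^{\imath\beta X^-_\ep}$ agree on the support of $h$, except in $[U-\ep,U+\ep]$. Therefore
$$
\Big|c_\ep\int h\,\big(e^{\imath\beta X_\ep^+}-e^{\imath\beta X_\ep^-}\big)\Big|\le4\,\ep\,c_\ep\sup|h|\le C_{\rho,h}\,\ep^{1-\beta^2/2}\longrightarrow0 .
$$
We conclude that $M_\beta(X^+)=M_\beta(X^-)$ almost surely.

\smallskip

\noindent
{\it Step 2: Conclusion.} The function $\theta(x)=\frac{2\pi}\beta\int_x^1f$ is strictly monotone on $J$, and (\ref{eq:diff}) gives $X^+(f)-X^-(f)=\theta(U)$. By Step 1, on the event $\{X^-(f)=F(M_\beta(X^-))\}$ we have almost surely
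$$
U=\theta^{-1}\big(X^+(f)-F(M_\beta(X^+))\big).
$$
This event is thus negligible, by Lemma \ref{lem:shift} (ii) applied to $X^+$. Since the law of $X^-$ on $I_0$ is equivalent to $\bq$, we obtain (\ref{eq:no-Q}).
\end{proof}

\subsection{The critical parameter}

It remains to see that the two regimes do not alternate. This comes from the factorization of Wick exponentials.

\begin{proposition}\label{prop:monotone}
Let $0<\al<\beta<1$. If $(R_\beta)$ holds, then so does $(R_\al)$.
\end{proposition}

\begin{proof}
Let $\om^1,\om^2$ have law $\bq$, with $M_\al(\om^1)=M_\al(\om^2)$. Take a field $X$ as in (\ref{eq:def-X}), independent of $(\om^1,\om^2)$, and set $\si=(\beta^2-\al^2)^{1/2}$. The fields
$$
\hat\om^i=\frac{\al\,\om^i+\si X}{\beta},\qquad i=1,2,
$$
have law $\bq$ on $I_0$. By independence, $e^{\di\imath\beta\hat\om^i_\ep}=e^{\di\imath\al\om^i_\ep}\,e^{\di\imath\si X_\ep}$. Integrate this identity against $h\in C_c^\infty(I_0)$ and condition on $(\om^i,S_NX)$. According to (\ref{eq:wick-rules}), this replaces $X_\ep$ by $(S_NX)*\rho_\ep$, which converges to $S_NX$ together with all its derivatives. Letting $\ep\to0$, we get
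$$
\be\big[M_\beta(\hat\om^i)(h)\,\big|\,\om^i,S_NX\big]=M_\al(\om^i)\big(h\,e^{\di\imath\si S_NX}\big).
$$
The right hand side does not depend on $i$, and the left hand side converges to $M_\beta(\hat\om^i)(h)$ as $N\to\infty$. Hence $M_\beta(\hat\om^1)=M_\beta(\hat\om^2)$. By $(R_\beta)$ and Lemma \ref{lem:coupling}, the difference $\hat\om^1-\hat\om^2=\frac\al\beta(\om^1-\om^2)$ is constant. A second application of that lemma gives $(R_\al)$.
\end{proof}

Our main result is now obtained by putting the pieces together.

\begin{theorem}\label{thm:main}
There is a universal constant $\beta_c\in(0,1/\sqrt2]$ with the following properties. Let $\gga$ satisfy condition (1) of Hypothesis \ref{hyp:field}, and let $\mu$ be its chaos with parameter $\beta\in(0,1)$.

\smallskip

\noindent
\emph{(i)} If $\beta<\beta_c$, then $\gga'$ is measurable with respect to $\mu$.

\smallskip

\noindent
\emph{(ii)} If $\beta>\beta_c$ and $\gga$ is nondegenerate, then $\gga'$ is not measurable with respect to $\mu$.
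\end{theorem}

\begin{proof}
Let $\beta_c$ be the supremum of the $\beta\in(0,1)$ for which $(R_\beta)$ holds. Theorems \ref{thm:small} and \ref{thm:large} give $\beta_0\le\beta_c\le1/\sqrt2$. Property $(R_\beta)$ fails for $\beta>\beta_c$ by definition, and holds for $\beta<\beta_c$ by Proposition \ref{prop:monotone}.

For a nondegenerate field, an affine change of variable, Lemma \ref{lem:equiv} (i) and Remark \ref{rmk:same} show that the measurability of $\gga'$ is equivalent to $(R_\beta)$. This proves (ii), as well as (i) in the nondegenerate case.

For a general field, Lemma \ref{lem:equiv} (ii) and a partition of unity allow us to write any $f\in C_c^\infty(I)$ as a finite sum of test functions $f_m$, each supported in an interval on which $\gga$ is nondegenerate. When $\beta<\beta_c$, each $\gga'(f_m)$ is measurable with respect to the restriction of $\mu$ to that interval. Hence $\gga'(f)$ is measurable with respect to $\mu$.
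\end{proof}

\subsection{Relationship with existing results}

We close with three comments, on which none of the proofs depends.

\smallskip

\noindent
\emph{(i)} A heuristic count explains why the first order method of \cite{AJ} stops at $d=2$. At scale $y$, the regularized and normalized version of $\bar\mu\,\nabla\mu$ differs from a multiple of $\nabla\gga$ by a noise of size $y^{-1}$, which is averaged over about $y^{-d}$ cells. The resulting variance is of order $y^{d-2}$. It is bounded for $d=2$, where one can still average over scales, but it diverges for $d=1$. Theorem \ref{thm:large} shows that no other method can cover the whole range $\beta\in(0,1)$.

\smallskip

\noindent
\emph{(ii)} In the lattice model of \cite{GS}, the phase is observed at every site and one asks for an approximate reconstruction on large scales. Here no phase is observed at any point, and the reconstruction is exact. By \cite{AJ}, the continuum problem in the plane has no transition inside the range where the chaos exists, in contrast with Theorem \ref{thm:main}.

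\smallskip

\noindent
\emph{(iii)} The measure $\nu_\ga$ degenerates for $|\ga|\ge\sqrt2$, so that our construction of $X^\pm$ stops exactly at $\beta=1/\sqrt2$. It is tempting to conjecture that $\beta_c=1/\sqrt2$. We have not proved this, and the lower bound $\beta_0$ produced by Proposition \ref{prop:chains} is much smaller.

\section{Appendix}

We gather here the proofs of Lemmas \ref{lem:equiv} and \ref{lem:blocks}.

\begin{proof}[Proof of Lemma \ref{lem:equiv}]
For an open interval $J\subset I_0$, let $\ch_J$ be the completion of $C_c^\infty(J)$ for the norm $\be[X(f)^2]^{1/2}$. By (\ref{eq:def-X}), this is the norm of $H^{-1/2}(\T)$ up to equivalence. For functions supported in $[0,1]$, it is also equivalent to the norm of $H^{-1/2}(\R)$.

Suppose that $g\in H^1(J\times J)$. The difference between the covariance kernels of $\gga$ and $X$ on $J\times J$ is the sum of $g$ and of a smooth function, so that it extends to some $b\in H^1(\T^2)$. The Fourier coefficients of $b$ satisfy
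$$
\sum_{m,m'\in\Z}(1+|m|)(1+|m'|)\,|\hat b(m,m')|^2\le C\,\|b\|^2_{H^1(\T^2)} .
$$
Thus $b$ defines a Hilbert-Schmidt bilinear form on $H^{-1/2}(\T)$. Restricting it to $\ch_J$, we find a symmetric Hilbert-Schmidt operator $L_J$ such that
$$
\be[\gga(f_1)\gga(f_2)]=\langle({\rm Id}+L_J)f_1,f_2\rangle_{\ch_J},\qquad f_1,f_2\in C_c^\infty(J).
$$
Nondegeneracy on $J$ means that ${\rm Id}+L_J$ is bounded below by a positive constant. By the Feldman-H\'ajek theorem (see \cite{Bo}), two centered Gaussian laws whose covariances are related by such an operator are equivalent. Taking $J=I_0$, we get (i).

For (ii), fix $t_0\in I_0$ and an open interval $J_0\ni t_0$ whose closure lies in $I_0$. Let $J\subset J_0$ decrease to $\{t_0\}$, and call $P_J$ the orthogonal projection of $\ch_{J_0}$ onto $\ch_J$. An element of $\bigcap_J\ch_J$ is a distribution of $H^{-1/2}(\T)$ supported at one point, and is therefore zero. Hence $P_J\to0$ strongly. Since $L_{J_0}$ is compact, the norm of $L_J=P_JL_{J_0}P_J$ tends to $0$, and ${\rm Id}+L_J\ge1/2$ for $J$ small enough.
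\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:blocks}]
Note that $0<\tau\le2$. We distinguish two cases.

\smallskip

\noindent
{\it Case 1: $k\le n$.} For $t,t'\in W$ we have
$$
\be\big[(X^k(t)-X^k(t'))^2\big]\le\sum_{2^k\le m<2^{k+1}}m\,|t-t'|^2\le C\,4^{k-n}.
$$
Averaging over $t'$ against $\psi_{x,y}$ and using the Cauchy-Schwarz inequality, we obtain $|\ka_k(s,t)|\le C\,4^{k-n}$.

\smallskip

\noindent
{\it Case 2: $k>n$.} The covariance of $X^k$ is $K_k(u)=\sum_{2^k\le m<2^{k+1}}m^{-1}\cos mu$. It is bounded by $1$, and a summation by parts gives $|K_k(u)|\le C(2^k|u|)^{-1}$ for $0<|u|\le1$. Consequently $|K_k(u)|\le C(2^k|u|)^{-1/4}$. Now $\ka_k(s,t)$ is the average of
$$
K_k(s-t)-K_k(s-t')-K_k(s'-t)+K_k(s'-t')
$$
against $\psi_{x,y}(s')\psi_{x,y}(t')\,ds'dt'$. Each of the last three terms contributes at most $C(2^ky)^{-1/4}$, so that
$$
|\ka_k(s,t)|\le C\min\big\{1,\,(2^{k-n}\tau)^{-1/4}\big\}.
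$$

\smallskip

In both cases the first inequality of the lemma follows. For the second one, at most $C(1+\log(2/\tau))$ indices $k>n$ satisfy $2^{k-n}\tau\le1$, and the remaining terms are dominated by geometric series with bounded sums.
\end{proof}

\end{document}
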